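\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{situation}[lem]{Situation}
\newtheorem{question}[lem]{Question}
\newtheorem{pg}[lem]{}
\newtheorem*{remarks*}{Remarks}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\perf}{\mathrm{perf}}
\renewcommand{\phi}{\varphi}

\title{Galois reconstruction theorems for rational maps}
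\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hom-form of the Bogomolov--Pop conjecture over uncountable algebraically closed fields. An open homomorphism between the absolute Galois groups of two function fields either factors through the Galois group of a curve or is induced by an embedding of fields. There are corresponding results for pro-$\ell$ groups, for their abelian-by-central quotients, and for Galois cohomology modulo $\ell$.

These follow from a superrigidity theorem, in which one of the two fields may be an arbitrary extension of a function field and the embedding is replaced by a place. We also show that the mod-$\ell$ statement fails over every countable algebraically closed field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The absolute Galois group of the function field of a curve over an algebraically closed field is free \cite{Ha,Pop95}, so it remembers only the cardinality of the ground field. Bogomolov \cite{Bo} predicted that in dimension at least $2$ a small quotient of the Galois group already determines the function field. Over $\overline{\F}_p$ this was proved by Bogomolov--Tschinkel \cite{BT08,BT11} and Pop \cite{Pop12a}; see \cite{Pop18,To16} for further progress. Two recent preprints of OpenAI \cite{OA1,OA2} prove the conjecture over all algebraically closed fields, in its pro-$\ell$ and mod-$\ell$ forms. The work of Bogomolov and Tschinkel also inspired the theorems of Koll\'ar--Lieblich--Olsson--Sawin \cite{KLOS}, which recover a variety from its Zariski topology; these were extended in \cite{Ko,CO}.

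The reconstruction theorems just mentioned concern isomorphisms. Grothendieck's anabelian conjectures ask for more: maps between varieties should be recovered as well. Over arithmetic ground fields such results are due to Voevodsky \cite{Vo} and Mochizuki \cite{Mo}, and the lack of a geometric counterpart is pointed out in \cite[\S5.1]{KLOS}. Over algebraically closed fields, Pop \cite{Pop12b} recovers field embeddings from Galois homomorphisms that are assumed to respect decomposition graphs and rational quotients. Bogomolov--Rovinsky--Tschinkel \cite{BRT} relate places to homomorphisms of multiplicative groups that are assumed to preserve algebraic dependence. In this paper we recover rational maps from Galois groups with no such additional data.

Write $G_M$ for the absolute Galois group of a field $M$, and $\Pi^c_M$ and $\Pi^a_M$ for its maximal pro-$\ell$ abelian-by-central and abelian quotients. If $L$ is a function field over $\kappa$, a \emph{pencil} of $L$ is a relatively algebraically closed subfield of transcendence degree $1$ over $\kappa$.

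\begin{mainthm}[Hom-form of the Bogomolov--Pop conjecture]
Let $K$ and $L$ be function fields over algebraically closed fields $k$ and $\kappa$, with $k$ uncountable, and let $\ell$ be a prime invertible in both.
\begin{enumerate}
\item[{\bf A}.] An open homomorphism $G_L\to G_K$ either factors through $G_L\to G_F$ for a pencil $F$ of $L$, or is induced by an embedding $K\to L^{\perf}$. The same holds for maximal pro-$\ell$ Galois groups.
\item[{\bf B}.] Let $\phi:K^\times/\ell\to L^\times/\ell$ be a homomorphism with countable kernel such that $\phi(z)\cup\phi(1-z)=0$ for all $z\neq0,1$. Either the image of $\phi$ lies in $F^\times/\ell$ for a pencil $F$, or $\phi$ is an $\F_\ell^\times$-multiple of the map induced by an embedding $K\to L^{\perf}$.
\item[{\bf C}.] For an open homomorphism $\Pi^c_L\to\Pi^c_K$, the induced map $\Pi^a_L\to\Pi^a_K$ either factors through $\Pi^a_F$ for a pencil $F$, or is a $\Z_\ell^\times$-multiple of the map induced by an embedding $K\to L^{\perf}$.
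\end{enumerate}
Whenever the first alternative fails, the embedding is unique up to a power of Frobenius.
\end{mainthm}

In particular, the existence of dominant rational maps is a matter of group theory.

\begin{corollary*}
Let $X$ and $Y$ be complex varieties with $\dim X=d\geq2$. An open homomorphism $G_{\C(Y)}\to G_{\C(X)}$ is nonzero on $H^d(-,\Z/\ell)$ if and only if it is induced by a field endomorphism $\theta$ of $\C$ and a dominant rational map $Y\dashrightarrow X\otimes_\theta\C$. Thus $X$ is unirational if and only if $G_{\C(X)}$ receives such a homomorphism from $G_{\C(t_1,\dots,t_d)}$.
\end{corollary*}

The proof starts from the elements $\phi(z-a)$ with $a\in k$. Their cup products vanish, and we show in Section \ref{s:pencils} that uncountably many classes with this property must lie in a pencil. The supports of these classes label the points of a curve by elements of $k$. Comparing two pencils, we find that the labelling is homogeneous under the affine group of $k$. By Section \ref{s:labels} it then comes from a field embedding $k\to\kappa$ and a rational function, and this function is the image of $z$. In Section \ref{s:main} we show that the resulting map respects sums and products.

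\begin{remarks*}\hfill
\begin{enumerate}
\item The first alternative cannot be removed. Since $G_F$ is free of rank $|\kappa|$, it surjects onto $G_K$ as soon as $|\kappa|\geq|k|$. Nor can one require the embedding to map $k$ onto $\kappa$.
\item The full statements are Theorems \ref{t:super}, \ref{t:galois} and \ref{t:central}. In the first two, $K$ is an \emph{arbitrary} extension of a function field, and the embedding becomes a place. This is the superrigidity referred to in the abstract.
\item For every countable $k$, statement {\bf B} fails for all $K$ and $L$ of dimension at least $2$ (Proposition \ref{p:counter}). This contrasts with the case of isomorphisms \cite{OA2}. We do not know whether {\bf A} and {\bf C} hold for countable $k$.
\item We do not use the results of \cite{OA1,OA2}. Our only anabelian input is the standard construction of valuations recalled in Theorem \ref{t:rigid}. The use of Hilbert schemes to exploit uncountability follows \cite[\S5]{KLOS}. Section \ref{s:labels} is in the spirit of the group configurations of Evans--Hrushovski \cite{EH}, and its middle step is an elementary instance of the rigidity discovered by Borel and Tits \cite{BoT}.
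\end{enumerate}
\end{remarks*}

\subsection{Conventions}

The fields $k$ and $\kappa$ are algebraically closed of characteristic different from $\ell$, and $k$ is uncountable except in \S\ref{ss:counter}. We write $p$ for the characteristic exponent of $\kappa$, and $n$ always denotes a power of $\ell$. We abbreviate $M^\times/M^{\times n}$ to $M^\times/n$. \emph{Almost all} means all but finitely many, and \emph{nearly all} means all but countably many. Homomorphisms of profinite groups are continuous.

Purely inseparable extensions change neither Galois groups nor $M^\times/n$. So \emph{from now on $L$ denotes the perfect closure of a function field over $\kappa$}, and its pencils are perfect too. A \emph{model} of $L$ is a smooth affine $\kappa$-variety $Y$ whose function field has perfect closure $L$. A prime divisor $\mu\subset Y$ has a residue field $L_\mu=\kappa(\mu)^{\perf}$ and an order function with values in $\Z[1/p]$. The latter induces $\ord_\mu:L^\times/\ell\to\F_\ell$. The \emph{support} of a class $g\in L^\times/\ell$ is the finite set of $\mu$ with $\ord_\mu g\neq0$.

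For a pencil $F$, let $C_F$ be a smooth projective curve with $\kappa(C_F)^{\perf}=F$, and let $[F]=F^\times/\ell\subset L^\times/\ell$. Points of curves are closed points. A prime divisor is \emph{horizontal} for $F$ if its valuation is trivial on $F$, and \emph{vertical} otherwise. The pencil containing $u\in L\setminus\kappa$ is denoted $F(u)$.

Two classes $f,g\in L^\times/n$ \emph{commute} if $f\cup g=0$ in $H^2(L,\mu_n^{\otimes2})$. Every class commutes with itself, because $-1$ is an $n$th power. If $f$ and $g$ commute, then the residue of $g^{\ord_\mu f}/f^{\ord_\mu g}$ is an $n$th power in $L_\mu$ for every $\mu$.

\section{Pencils and valuations}\label{s:pencils}

\subsection{Some remarks on pencils}

\begin{pg}\label{p:facts}
We will use the following facts without further comment.
\begin{enumerate}
\item The classes with empty support on a model $Y$ form the finite group $H^1(Y,\mu_\ell)$. Hence an infinite (resp.\ uncountable) subgroup of $L^\times/\ell$ has infinite (resp.\ uncountable) total support.
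\item If $M\subset L$ is finitely generated over $\kappa$, then $L$ is the perfect closure of a separably generated, finitely generated extension of $M$. So each pencil $F$ admits a model smooth over $C_F$, and two distinct pencils admit a model smooth over $C_F\times C_{F'}$.
\item On the latter model no prime divisor is vertical for both pencils. Therefore $[F]\cap[F']$ is finite, and on any model only finitely many prime divisors are vertical for both.
\item A finite extension of fields containing $\mu_\ell$ induces a map on $(-)^\times/\ell$ with finite kernel. In particular, if $\mu$ is horizontal for $F$, then $[F]\to L_\mu^\times/\ell$ has finite kernel.
\end{enumerate}
\end{pg}

\begin{lem}\label{l:fiber}
For a pencil $F$ and $g\in L^\times$, the following are equivalent.
\begin{enumerate}
\item $g\in F^\times L^{\times n}$.
\item $g$ is an $n$th power in $L\overline F$.
\item The residue of $g$ is a nonzero $n$th power along infinitely many vertical prime divisors of a model.
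\end{enumerate}
\end{lem}
\begin{proof}
Since $\Gal(L\overline F/L)=G_F$, Kummer theory shows that (1) and (2) are equivalent. Clearly (1) implies (3). Assume (3), and shrink the model $Y$ so that it is smooth over $C_F$ and $g$ is a unit. Almost all fibers of $Y\to C_F$ are irreducible, and over infinitely many of them the cover $u^n=g$ has $n$ irreducible components. The same then holds over the geometric generic fiber, which is (2).
\end{proof}

\begin{lem}\label{l:central}
Let $B\subset L^\times/n$ be a subgroup whose image in $L^\times/\ell$ is an infinite subgroup of $[F]$. If $g\in L^\times$ commutes with $B$, then $g\in F^\times L^{\times n}$.
\end{lem}
\begin{proof}
There are infinitely many prime divisors $\mu$ along which some $f\in B$ has order prime to $\ell$, and they are vertical. For almost all of them $g$ is a unit, and then $f\cup g=0$ shows that its residue is an $n$th power. Apply Lemma \ref{l:fiber}.
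\end{proof}

\begin{lem}\label{l:bertini}
Let $u_1,u_2\in L$ be algebraically independent over $\kappa$ and let $g\in L^\times/\ell$ be nontrivial. Then $g\notin[F(u_1+cu_2)]$ for almost all $c\in\kappa$.
\end{lem}
\begin{proof}
Choose a model $Y$ such that $(u_1,u_2):Y\to\A^2$ is smooth and $g$ defines a connected \'etale cover $Y'\to Y$ of degree $\ell$. By Bertini's theorem \cite[6.3]{Jo}, the preimage in $Y'$ of a general line is irreducible. So for almost all $c$, and then for almost all $e$, the class $g$ is nontrivial on the divisor $u_1+cu_2=e$. An element of $[F(u_1+cu_2)]$ is trivial on almost all of these divisors.
\end{proof}

\begin{lem}\label{l:scalar}
Let $M\supset k$ be a field and $\psi:M\to L$ an embedding with $\psi(k)\subset\kappa$. Assume that $\psi(M)$ contains two elements algebraically independent over $\kappa$. Let $\beta:M^\times\to L^\times/\ell$ be a homomorphism with $\beta(f)\in[F(\psi f)]$ whenever $\psi f\notin\kappa$. Then $\beta=\psi^\epsilon$ for some $\epsilon\in\F_\ell$.
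\end{lem}
\begin{proof}
Fix $f\in M^\times$. Choose $r,w\in M^\times$ such that $\psi(fr^\ell)$ and $\psi(w)$ are algebraically independent over $\kappa$. Let $u_1$ be an $\ell$th root of $\psi(fr^\ell)$, and put $u_2=u_1\psi(w)$ and $L_1=L(u_1)$. For $c\in k$, the element $f_c=fr^\ell(1+cw)^\ell$ satisfies
$$\beta(f_c)=\beta(f),\qquad \psi(f_c)=(u_1+\psi(c)u_2)^\ell.$$
So the image of $\beta(f)$ in $L_1^\times/\ell$ lies in $[F(u_1+\psi(c)u_2)]$ for every $c\in k$. By Lemma \ref{l:bertini} this image is trivial, which means that $\beta(f)$ is a power of $\psi(f)$ in $L^\times/\ell$. Thus $\beta$ factors through an endomorphism of the image of $M^\times$ in $L^\times/\ell$ for which every nonzero vector is an eigenvector. Such an endomorphism is a scalar.
\end{proof}

\subsection{A Castelnuovo--de Franchis theorem modulo $\ell$}

\begin{thm}\label{t:cdf}
An uncountable subgroup $A\subset L^\times/\ell$ whose elements commute pairwise lies in $[F]$ for a unique pencil $F$.
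\end{thm}
\begin{proof}
Uniqueness follows from \ref{p:facts}(3). By Lemma \ref{l:central} it suffices to find a pencil with $A\cap[F]$ infinite. We may assume that $L$ has transcendence degree at least $2$. Note that $\kappa$ is uncountable.

Fix a model $Y$ and a projective closure of it. The support of $A$ is uncountable, so infinitely many of its members have closures with the same Hilbert polynomial. Hence there is an irreducible locally closed subvariety $T$ of the Hilbert scheme, of positive dimension, in which members of the support are dense. After shrinking $T$, the universal family $U\to T$ has geometrically integral fibers.

Let $A_0\subset A$ be a countably infinite subgroup, and represent each $g\in A_0$ by a function on $Y$. Since $g$ commutes with $A$, its residue is a nonzero $\ell$th power along almost every member of the support of $A$. By constructibility, this holds along $U_t$ for all $t$ in a dense open subset $T_g\subset T$. Choose an irreducible curve $T'\subset T$ through a point of $\bigcap_{g\in A_0}T_g$. The variety $U|_{T'}$ has the same dimension as $Y$ and dominates it. Let $L'/L$ be a finite Galois extension containing its function field, and let $E$ be the pencil of $L'$ containing $\kappa(T')$. By Lemma \ref{l:fiber}, applied to $U|_{T'}$, the image of $A_0$ in $L'^\times/\ell$ lies in $[E]$.

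This image is infinite and is fixed by $\Gal(L'/L)$, so $E$ is stable under $\Gal(L'/L)$ by \ref{p:facts}(3). Therefore $F=E\cap L$ is a pencil of $L$. The group $A_0$ dies in $L'\overline F$, which is a finite extension of $L\overline F$. So a subgroup of finite index dies in $L\overline F$, and this subgroup lies in $[F]$ by Lemma \ref{l:fiber}.
\end{proof}

\subsection{Valuation theory lemmas}

Let $K$ be any field containing $k$. A \emph{character} is a homomorphism $K^\times\to\F_\ell$. Two characters $\sigma,\tau$ \emph{alternate} if
$$\sigma(z)\tau(1-z)=\sigma(1-z)\tau(z)\quad\text{for all }z\neq0,1.$$
A character is \emph{inertial} for a valuation $v$ if it vanishes on $\OO_v^\times$. Two characters that are inertial for the same valuation alternate, since either one of $z$, $1-z$ is a unit or the two have the same value.

The following comes from the theory of rigid elements \cite{AEJ}. It is a consequence of the main theorem on C-pairs in \cite{To17}, with coefficients in $\Z/\ell$.

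\begin{thm}\label{t:rigid}
If two linearly independent characters alternate, then some nonzero linear combination of them is inertial for a valuation of $K$.
\end{thm}

The next lemma is also known (see \cite{To17}); we include the short deduction.

\begin{lem}\label{l:val}
Suppose that $\sigma$ alternates with two characters $\tau_1,\tau_2$ that do not alternate with each other. Then $\sigma$ is inertial for a valuation $v$ such that every character alternating with $\sigma$ vanishes on $1+\m_v$.
\end{lem}
\begin{proof}
Suppose first that $\sigma$ is inertial for some $v$. After coarsening $v$, we may assume that $\sigma$ vanishes on no nonzero convex subgroup of the value group. Let $\tau$ alternate with $\sigma$ and let $0\neq x\in\m_v$. If $\sigma(x)\neq0$, the defining identity gives $\tau(1-x)=0$. Otherwise choose $y$ with $0<v(y)<v(x)$ and $\sigma(y)\neq0$. Then $(1-x)(1-y)=1-z$ with $v(z)=v(y)$, so $\tau(1-x)=\tau(1-z)-\tau(1-y)=0$. This proves the lemma for inertial $\sigma$.

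Now suppose that $\sigma$ is not inertial for any valuation. Neither $\tau_i$ is a multiple of $\sigma$. By Theorem \ref{t:rigid}, after adding a multiple of $\sigma$ to $\tau_i$ we may assume that $\tau_i$ is inertial for some $v_i$. By the first paragraph we may also assume that $\sigma$ vanishes on $1+\m_{v_i}$. The $\tau_i$ still do not alternate, so $v_1$ and $v_2$ are incomparable. Let $w$ be their finest common coarsening. They induce independent valuations on the residue field of $w$, so the approximation theorem gives $\OO_w^\times=(1+\m_{v_1})(1+\m_{v_2})$. Thus $\sigma$ is inertial for $w$, a contradiction.
\end{proof}

\section{Labelled curves}\label{s:labels}

\subsection{Labellings}

In this section a \emph{curve field} is the perfect closure of a one-variable function field over $\kappa$. A finite extension of curve fields induces a surjection on points with finite fibers, unramified at almost all points.

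\begin{defn}
A \emph{labelling} of a curve field $F$ is a map $\pi:S\to k$ with finite fibers, defined on an uncountable set $S$ of points of $C_F$. Two labellings of $F$ \emph{agree} if they have the same domain and the same values outside a finite set. Labellings of two curve fields are \emph{commensurable} if they agree after pullback along $\kappa$-embeddings into a third curve field.

Let $\theta:k\to\kappa$ be a field embedding and $t\in F\setminus\kappa$. We say that $(\theta,t)$ \emph{describes} $\pi$ if, for nearly all points $c$, we have $c\in S$ if and only if $t(c)\in\theta(k)$, and in that case $t(c)=\theta(\pi(c))$.
\end{defn}

Commensurability is an equivalence relation. The group $\Aff(k)$ of maps $a\mapsto\lambda a+s$ acts on labellings by composition, and this action respects commensurability.

\subsection{Homogeneous labellings}

\begin{prop}\label{p:label}
Let $\pi$ be a labelling of $F$ that is commensurable with $\gamma\pi$ for every $\gamma\in\Aff(k)$. Then there is an embedding $\theta:k\to\kappa$ with the following property: every labelling of a curve field $F'$ commensurable with $\pi$ is described by $(\theta,t')$ for a unique $t'\in F'$.
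\end{prop}
\begin{proof}
\emph{Step 1: passing to a quotient curve.} Let $\Omega$ be an algebraic closure of $F$. Consider labellings of curve fields inside $\Omega$, and identify two of them if they agree on a larger curve field inside $\Omega$. The group $\Aut(\Omega/\kappa)$ acts on the resulting classes, and its orbits are the commensurability classes. Let $H$ be the stabilizer of $\pi$. It contains $\Gal(\Omega/F)$.

Since $S$ is uncountable, there is an integer $m$ such that infinitely many nonempty fibers of $\pi$ have at most $m$ points. Let $s_1,\dots,s_r\in H$ have distinct restrictions to $F$, and let $F_1$ be the compositum of the $s_iF$. We get $r$ maps from the points of $C_{F_1}$ onto those of $C_F$. At almost every point their values are distinct, and are either all unlabelled or all labelled alike. So almost every nonempty fiber of $\pi$ has at least $r$ points, and $r\leq m$.

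Hence $H$ acts through a finite group on the compositum of all the $sF$ with $s\in H$. The fixed field $E\subset F$ is a curve field, and $H=\Gal(\Omega/E)$. This finite group is transitive on the fibers over $C_E$, so $\pi$ agrees with the pullback of a labelling of $E$. We replace $F$ by $E$.

Now no nontrivial element of $\Aut(E/\kappa)$ preserves $\pi$. An automorphism of $\Omega$ carrying $\pi$ to $\gamma\pi$ normalizes $H$, so it preserves $E$. Therefore, for each $\gamma$, there is a unique $\kappa$-automorphism of $E$ whose action $\rho(\gamma)$ on points makes $\pi\rho(\gamma)$ agree with $\gamma\pi$. The map $\rho$ is an injective homomorphism.

\emph{Step 2: the field embedding.} The group $\Aff(k)$ is generated by conjugates of the divisible group $k^\times$, so it has no nontrivial homomorphism to $\Z$ or to a finite group. If $p>1$, each automorphism of $E$ carries $\kappa(C_E)$ to $\kappa(C_E)^{p^j}$ for some $j\in\Z$, and $j$ is a homomorphism. So in all characteristics $\rho$ takes values in the identity component of $\Aut(C_E)$. This group is then noncommutative, whence $C_E\cong\PP^1$.

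The image of the translations is an infinite commutative subgroup of $\PGL_2(\kappa)$, so it has one or two fixed points. These are fixed by all of $\Aff(k)$. If there were two, the image of $\rho$ would be commutative. So there is exactly one, which we call $\infty$, and translations act as translations. The commutative group $\rho(k^\times)$ contains an element that is not a translation, and hence has a second fixed point $0$. Choose the coordinate $t$ accordingly, scaled so that $\rho(a\mapsto a+1)$ is $t\mapsto t+1$. Then
$$\rho(a\mapsto\lambda a+s)=(t\mapsto\chi(\lambda)t+\theta(s)),$$
with $\theta$ additive, $\chi$ multiplicative, and $\theta(\lambda s)=\chi(\lambda)\theta(s)$. Taking $s=1$ shows that $\chi=\theta$ on $k^\times$, so $\theta$ is a field embedding.

\emph{Step 3: $(\theta,t)$ describes $\pi$.} Identify points with their $t$-coordinates. Each $\gamma$ has a finite set of \emph{exceptional} points, where $\pi\rho(\gamma)$ and $\gamma\pi$ differ. Fix a countably infinite subfield $k_0\subset k$. Let $N$ be a countable set of points, stable under $\rho(\Aff(k_0))$, that contains $\infty$ and the exceptional points of all $\gamma\in\Aff(k_0)$.

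Let $c\in S\setminus N$, and let $s\in k$ satisfy $c+\theta(s)\notin N$. Choose $h\in k_0$ such that $c+\theta(h)$ is not exceptional for translation by $s$. Translating successively by $h$, $s$ and $-h$, we see that $c+\theta(s)$ has label $\pi(c)+s$. Put $\delta=c-\theta(\pi(c))$. We have shown that
\begin{equation}\label{e:coset}
\delta+\theta(a)\text{ has label }a\text{ for all }a\in k\text{ with }\delta+\theta(a)\notin N.
\end{equation}
For $\lambda\in k_0^\times$, the point $\theta(\lambda)c$ also lies in $S\setminus N$, and the corresponding value of $\delta$ is $\theta(\lambda)\delta$. Hence, for nearly all $a$, all the points $\theta(\lambda)\delta+\theta(a)$ with $\lambda\in k_0^\times$ have label $a$. The fibers of $\pi$ are finite, so $\delta=0$. Thus $S\setminus N\subset\theta(k)$, and \eqref{e:coset} shows that $(\theta,t)$ describes $\pi$.

Finally, let $\pi'$ be a labelling of $F'$ commensurable with $\pi$. Embed $F'$ in $\Omega$ so that $\pi'$ and $\pi$ define the same class. Then $\Gal(\Omega/F')\subset H$, so $E\subset F'$ and we may take $t'=t$. Two choices of $t'$ coincide at infinitely many points, so they are equal.
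\end{proof}

\section{The superrigidity theorem}\label{s:main}

\subsection{Statements of results}

Let $K$ be any field containing $k$. Call a homomorphism $\phi:K^\times/\ell\to L^\times/\ell$ \emph{compatible} if $\phi(z)$ and $\phi(1-z)$ commute for all $z\neq0,1$. We also regard $\phi$ as a map on $K^\times$; it is trivial on $k^\times$.

For $z\in K\setminus k$ put $A_z=\phi(k(z)^\times)$. The identity
\begin{equation}\label{e:steinberg}
\frac{z-a}{b-a}+\frac{z-b}{a-b}=1\qquad(a\neq b\in k)
\end{equation}
shows that the elements of $A_z$ commute pairwise. We say that $z$ is \emph{large} if $A_z$ is uncountable. In that case Theorem \ref{t:cdf} gives a unique pencil $F_z$ with $A_z\subset[F_z]$, and we write $C_z$ for its curve.

\begin{situation}\label{sit}
The homomorphism $\phi$ is compatible, and there are $x_1,x_2\in K\setminus k$ such that the maps $k(x_i)^\times/\ell\to L^\times/\ell$ have countable kernels and $F_{x_1}\neq F_{x_2}$.
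\end{situation}

\begin{thm}\label{t:super}
In Situation \ref{sit}, there is a place $\psi:K\to L\cup\{\infty\}$, trivial on $k$, and an $\epsilon\in\F_\ell^\times$ such that
$$\phi(z)=\psi(z)^\epsilon\quad\text{whenever }\psi(z)\neq0,\infty.$$
Such a place is unique up to a power of Frobenius. An element $z$ is large if and only if $\psi(z)\in L\setminus\kappa$, and then $F_z=F(\psi z)$.
\end{thm}

\begin{pg}\label{p:B}
This implies statement {\bf B}. More generally, let $K_0\subset K$ be a function field over $k$ such that $K_0^\times/\ell\to L^\times/\ell$ has countable kernel. For each $x\in K_0\setminus k$ the kernel on $k(x)^\times/\ell$ is countable, so $x$ is large. If all the $F_x$ equal one pencil $F$, then $\phi(K_0^\times)\subset[F]$. Otherwise we are in Situation \ref{sit}. The place $\psi$ is then an embedding on $K_0$, and $\psi(K_0)$ contains two elements algebraically independent over $\kappa$.
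\end{pg}

We work in Situation \ref{sit} for the rest of this section.

\subsection{The labelling of a large element}

Call a prime divisor \emph{admissible} if it is horizontal for $F_{x_1}$ or for $F_{x_2}$. We shrink all models so that their prime divisors are admissible. Put $\sigma_\mu=\ord_\mu\circ\,\phi$, and let $P_\mu\subset L^\times/\ell$ be the image of the principal units at $\mu$. Thus $\ker(\ord_\mu)/P_\mu=L_\mu^\times/\ell$.

\begin{lem}\label{l:transport}
Let $\mu$ be admissible with $\sigma_\mu\neq0$. There is a valuation $v_\mu$ of $K$, trivial on $k$, for which $\sigma_\mu$ is inertial and $\phi(1+\m_{v_\mu})\subset P_\mu$. If $y$ is large and $\mu$ is horizontal for $F_y$, then $v_\mu$ is trivial on $k(y)$.
\end{lem}
\begin{proof}
Let $D$ be the group of characters $\tau\circ\phi$, where $\tau:L^\times/\ell\to\F_\ell$ vanishes on $P_\mu$. Taking the residue of $\phi(z)\cup\phi(1-z)$ at $\mu$ shows that $\sigma_\mu$ alternates with every element of $D$.

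Let $y$ be large with $\mu$ horizontal for $F_y$. Such a $y$ exists because $\mu$ is admissible. Since $A_y\cap P_\mu$ is finite, two elements of $D$ are linearly independent on $k(y)^\times$. They do not alternate, by \eqref{e:steinberg}. Lemma \ref{l:val} now gives a valuation $v=v_\mu$ for which $\sigma_\mu$ is inertial and $\phi(1+\m_v)\subset P_\mu$. For every $y$ as above, it follows that
\begin{equation}\label{e:finite}
\phi\bigl((1+\m_v)\cap k(y)\bigr)\text{ is finite.}
\end{equation}

First take $y$ to be one of the $x_i$. Suppose $v$ is nontrivial on $k$, and let $t$ be one of $y^{\pm1}$ with $v(t)\geq0$. The elements $1+at$ with $a\in k\cap\m_v$ give uncountably many classes in $k(y)^\times/\ell$. This contradicts \eqref{e:finite} and Situation \ref{sit}, so $v$ is trivial on $k$.

Now let $y$ be any element as above. If $v$ were nontrivial on $k(y)$, it would be the valuation at a point of $\PP^1(k)$. Its principal units have index $\ell$ in $k(y)^\times/\ell$, so $A_y$ would be finite by \eqref{e:finite}.
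\end{proof}

Let $z$ be large. Each point $c$ of $C_z$ defines a character $\chi_c=\ord_c\circ\,\phi$ of $k(z)^\times$. Let $S_z$ be the set of $c$ for which $\chi_c$ is a nonzero multiple of the order at $z=a$ for some $a\in k$, and put $\pi_z(c)=a$.

\begin{lem}\label{l:label}
The map $\pi_z$ is a labelling of $F_z$, and $\chi_c=0$ for almost all $c\notin S_z$. If $z$ is $x_1$ or $x_2$, then nearly all elements of $k$ occur as labels.
\end{lem}
\begin{proof}
Take a model smooth over $C_z$. Almost every $c$ is the image of a prime divisor $\mu$, and $\sigma_\mu$ restricts to $\chi_c$. If $\chi_c\neq0$, then $v_\mu$ is nontrivial on $k(z)$ and trivial on $k$. So it restricts to the valuation at some $a\in k\cup\{\infty\}$, and $\chi_c$ is a multiple of the order at $a$.

The points with $a=\infty$ lie in the support of $\phi(z)$, and those with a given $a\in k$ lie in the support of $\phi(z-a)$. Both sets are finite. The set $S_z$ is uncountable because the support of $A_z$ is. If $a$ is not a label, then $\phi(z-a)$ is supported on a finite set independent of $a$, so it lies in a fixed finite group. For $z=x_i$ this happens for only countably many $a$.
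\end{proof}

Let $x$ and $y$ be large with $F_x\neq F_y$. Choose a model $Y$ smooth over $C_x\times C_y$, and let $W\subset C_x\times C_y$ be its image, a dense open set. Suppose a prime divisor $\mu\subset Y$ lies over $c\in S_x$, with label $a$. Then $v_\mu$ is trivial on $k(y)$, and $v_\mu(x-a)>0$. In particular, $x$ and $y$ are algebraically independent over $k$.

\begin{lem}\label{l:incidence}
Let $(c,d)\in W$ have labels $(a,b)$, and let $\omega\subset Y$ be a component of the fiber over $(c,d)$. Let $R\in k(X_1,X_2)$ be regular at $(a,b)$, and assume that $R(a,X_2)$ vanishes at $b$ to a finite order prime to $\ell$. Then $\omega$ lies on a member of the support of $\phi(R(x,y))$.
\end{lem}
\begin{proof}
Let $\mu$ be the component of the fiber over $c$ that contains $\omega$. Then $R(x,y)/R(a,y)\in1+\m_{v_\mu}$. So $\phi(R(x,y))$ and $\phi(R(a,y))$ have the same image in $L_\mu^\times/\ell$. Since $\mu\to C_y$ is smooth, this image has order $\chi_d(R(a,y))\neq0$ along $\omega$. If no member of the support of $\phi(R(x,y))$ contained $\omega$, this class would be represented by a unit of the factorial ring $\OO_{Y,\omega}$. Its image would then have order $0$ along $\omega$.
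\end{proof}

\begin{prop}\label{p:comm}
For every large $z$ and every $\gamma\in\Aff(k)$, the labellings $\pi_z$ and $\gamma\pi_{x_1}$ are commensurable.
\end{prop}
\begin{proof}
Let $y$ be $x_1$ or $x_2$, and let $x$ be large with $F_x\neq F_y$. We first show that $\pi_x$ and $\gamma\pi_y$ are commensurable for almost all $\gamma$.

There is an $m$ such that, for almost all $c$, at most $m$ points $(c,d)$ lie outside $W$. Let $\gamma_0,\dots,\gamma_m\in\Aff(k)$ be distinct. For nearly all $c\in S_x$, the elements $\gamma_j^{-1}\pi_x(c)$ are distinct, and by Lemma \ref{l:label} they are labels of points $d_j\in S_y$. One of the pairs $(c,d_j)$ lies in $W$. It follows that, for all but at most $m$ elements $\gamma$, there are infinitely many $(c,d)\in W$ with $\pi_x(c)=\gamma\pi_y(d)$.

Fix such a $\gamma$, and apply Lemma \ref{l:incidence} with $R=X_1-\gamma(X_2)$. Some member $\nu$ of the support of $\phi(x-\gamma y)$ contains infinitely many of the resulting $\omega$. These involve infinitely many $c$ and infinitely many $d$, so $\nu$ is horizontal for both $F_x$ and $F_y$. Thus $v_\nu$ is trivial on $k(x)$ and on $k(y)$. Since $\sigma_\nu(x-\gamma y)\neq0$, the elements $x$ and $\gamma y$ have the same residue at $v_\nu$. Consequently
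$$\phi(h(x))=\phi(h(\gamma y))\ \text{ in }L_\nu^\times/\ell\quad\text{for all }h\in k(X)^\times.$$
These classes form an infinite group, so $F_x$ and $F_y$ lie in the same pencil $M$ of $L_\nu$. The equality then holds in $M^\times/\ell$. Taking orders at the points of $C_M$ that are unramified over both fields, we see that the pullbacks of $\pi_x$ and $\gamma\pi_y$ agree.

In particular, $\pi_{x_1}$ is commensurable with $\gamma\pi_{x_2}$ for almost all $\gamma$. Every element of $\Aff(k)$ has the form $\gamma\gamma'^{-1}$ with $\gamma$ and $\gamma'$ in this cofinite set. So all the $\gamma\pi_{x_1}$ and $\gamma\pi_{x_2}$ are commensurable with each other. For general $z$, the pencil $F_z$ differs from some $F_{x_i}$, and the first part applies.
\end{proof}

By Proposition \ref{p:label} we can now fix an embedding $\theta:k\to\kappa$ such that, for each large $z$, there is a unique $z'\in F_z\setminus\kappa$ for which $(\theta,z')$ describes $\pi_z$.

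\subsection{The case of two variables}

\begin{prop}\label{p:two}
Let $x$ and $y$ be large with $F_x\neq F_y$, and let $\psi:k(x,y)\to L$ be the embedding that extends $\theta$ and sends $x,y$ to $x',y'$. Then every $z\in k(x,y)\setminus k$ is large, with $z'=\psi(z)$. Moreover $\phi=\psi^\epsilon$ on $k(x,y)^\times$ for some $\epsilon\in\F_\ell^\times$ that does not depend on $x$ and $y$.
\end{prop}
\begin{proof}
Keep the notation $Y$ and $W$, and write $z=R(x,y)$. By symmetry we may assume that $R\notin k(X_1)$. Then $R=R_1(X_1,X_2^q)$, where $q$ is a power of $p$ and $\partial R_1/\partial X_2\neq0$. So there is a dense open set $U\subset\A^2_k$ such that, for $(a,b)\in U$:
\begin{enumerate}
\item[(i)] $R$ is regular at $(a,b)$, and $R(a,X_2)-R(a,b)$ vanishes to order $q$ at $b$;
\item[(ii)] every $(c,d)$ with $x'(c)=\theta(a)$ and $y'(d)=\theta(b)$ lies in $W$.
\end{enumerate}
Nearly every $a\in k$ is the label of a point $c\in S_x$ with $x'(c)=\theta(a)$, and likewise for $y$. For nearly all $e\in k$, the curve $R=e$ therefore contains infinitely many points $(a,b)\in U$ whose coordinates are both labels of this kind. Indeed, we need only exclude those $e$ for which the curve misses $U$ or contains one of countably many lines $X_1=a$ or $X_2=b$.

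Fix such an $e$ and apply Lemma \ref{l:incidence} to $R-e$. Some member $\nu_e$ of the support of $\phi(z-e)$ contains infinitely many subvarieties $\omega$, of codimension $2$ in $Y$, on which $\psi(z)=\theta(e)$. These are dense in $\nu_e$, so $\psi(z)=\theta(e)$ on $\nu_e$.

The $\nu_e$ are distinct, so $z$ is large. They are vertical for both $F_z$ and $F(\psi z)$, so these pencils coincide. The image $c_e$ of $\nu_e$ in $C_z$ satisfies $\psi(z)(c_e)=\theta(e)$ and $\chi_{c_e}(z-e)\neq0$. By Lemma \ref{l:label}, almost every $c_e$ has label $e$. Thus $z'$ and $\psi(z)$ coincide at infinitely many points, and $z'=\psi(z)$.

We have shown that $\phi(z)\in[F(\psi z)]$ for every nonconstant $z\in k(x,y)$. Lemma \ref{l:scalar} gives $\phi=\psi^\epsilon$, and $\epsilon\neq0$ because $x$ is large. The exponent is determined by the restriction of $\phi$ to $k(x)^\times$ together with $x'$, and equally by the corresponding data for $y$. Since each large element can be paired with $x_1$ or $x_2$, it equals the exponent of the pair $(x_1,x_2)$.
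\end{proof}

\subsection{Construction of the place}

Put $K_1=k(x_1,x_2)$, and let $\OO\subset K$ be the additive group generated by the large elements. It contains $K_1$. By Proposition \ref{p:two}, if $z$ is large then so are $-z$ and $1/z$, with $(-z)'=-z'$ and $(1/z)'=1/z'$.

We will use auxiliary elements $w=c_1x_1+c_2x_2$ with $(c_1,c_2)\in k^2$. For $u\in L$ and a pencil $F$, the condition $u+w'\in F$ confines $(c_1,c_2)$ to a proper affine subspace. So $w$ can be chosen to avoid any finite number of such conditions.

\begin{lem}\label{l:ring}
The group $\OO$ is a local subring of $K$, and $z\mapsto z'$ extends to a ring homomorphism $\psi:\OO\to L$ whose kernel is the maximal ideal. The large elements are the $z\in\OO$ with $\psi(z)\notin\kappa$. We have $\phi=\psi^\epsilon$ on $\OO^\times$.
\end{lem}
\begin{proof}
Let $z_1,\dots,z_r$ be large, and suppose that $\zeta=\sum z_i'$ is not in $\kappa$. We claim that $\sum z_i$ is large and that $(\sum z_i)'=\zeta$.

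For $r=2$, choose $w$ with $w'\notin F_{z_1}\cup F_{z_2}$ and $z_1'+w'\notin F(\zeta)$. By Proposition \ref{p:two}, the elements $z_1+w$ and $z_2-w$ are large, with images $z_1'+w'$ and $z_2'-w'$. These images have sum $\zeta$, so they lie in different pencils. A second application of Proposition \ref{p:two} proves the claim. For general $r$, choose $w$ such that none of the sums $w'+z_1'+\dots+z_j'$ lies in $\kappa$. Then add the terms of $w+z_1+\dots+z_r-w$ one at a time.

If $\sum z_i=0$, apply the claim to $w+\sum z_i$ for a suitable $w$ to see that $\sum z_i'=0$. So $z\mapsto z'$ extends to an additive map $\psi:\OO\to L$, and the description of the large elements follows from the claim.

Given large $z_1$ and $z_2$, choose $w$ with $w'\notin F_{z_1}$ and $z_2'+w'\notin F_{z_1}$. Proposition \ref{p:two} applies to both terms of $z_1z_2=z_1(z_2+w)-z_1w$. It shows that $z_1z_2\in\OO$ and $\psi(z_1z_2)=z_1'z_2'$. Hence $\OO$ is a ring and $\psi$ is a ring homomorphism.

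Finally, let $z\in\OO$ with $\psi(z)\neq0$. For a suitable $w\in K_1^\times$, the element $zw$ is large. Then $z^{-1}=w(zw)^{-1}\in\OO$, and $\phi(z)=\phi(zw)/\phi(w)=\psi(z)^\epsilon$.
\end{proof}

\begin{lem}\label{l:valring}
The ring $\OO$ is a valuation ring of $K$.
\end{lem}
\begin{proof}
Choose a model $Y$ for which $(x_1',x_2'):Y\to\A^2$ is smooth. Choose $a_1,a_2\in k$ and a closed point $P\in Y$ over $(\theta a_1,\theta a_2)$. Put
$$x=\frac{x_1-a_1}{x_2-a_2},\qquad y=(x_1-a_1)+(x_2-a_2)^2.$$
The function field of the exceptional divisor of the blowup at $P$ is purely transcendental over $\kappa(x')$, and $F_x$ embeds in its perfect closure. Therefore $F_x=\kappa(x')^{\perf}$.

For $c\in\PP^1(\kappa)$, let $\mu_c$ be the component through $P$ of the preimage of the line $x'=c$. On $\kappa(x')$ the order along $\mu_c$ is the order at $c$. The function $y'$ is nonconstant on every $\mu_c$. Put $u=1/x$. For $c\neq0$, the divisor $\mu_c$ is then horizontal for both $F_y$ and $F_{u+y}$.

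The divisor $\mu_0$ is admissible, and $\sigma_{\mu_0}$ restricts on $k(x)^\times$ to $\epsilon$ times the order at $x=0$. So $v=v_{\mu_0}$ is defined and $v(x)>0$. It suffices to show that every $z$ with $v(z)\geq0$ lies in $\OO$.

Suppose that $v(z)\geq0$ and $z\notin\OO$. For each $h\in K_1$, the element $z-h$ is not large. So there is a class $\Gamma(h)\in L^\times/\ell$ with $\phi(z-h-a)=\Gamma(h)$ for infinitely many $a\in k$. We claim that
\begin{equation}\label{e:gamma}
\Gamma(h)/\Gamma(\tilde h)\in[F_{h-\tilde h}]\qquad\text{if }h,\tilde h\in K_1\text{ and }h-\tilde h\notin k.
\end{equation}
To see this, fix $\tilde a$ with $\phi(z-\tilde h-\tilde a)=\Gamma(\tilde h)$, and let $a$ run through the infinite set attached to $h$. Put $H_a=\phi(h-\tilde h+a-\tilde a)$. The identity
$$(z-\tilde h-\tilde a)-(z-h-a)=h-\tilde h+a-\tilde a$$
shows that $\Gamma(h)/H_a$ commutes with $\Gamma(\tilde h)/H_a$. Hence $\Gamma(h)/\Gamma(\tilde h)$ commutes with $\Gamma(\tilde h)/H_a$ for each such $a$, and so with all the ratios $H_a/H_b$. Since $\phi=\psi^\epsilon$ on $K_1^\times$, these ratios generate an infinite subgroup of $[F_{h-\tilde h}]$. Now \eqref{e:gamma} follows from Lemma \ref{l:central}.

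Consider $g=\Gamma(u)/\Gamma(0)\in[F_x]$. By \eqref{e:gamma},
$$g=\frac{\Gamma(u)}{\Gamma(u+y)}\cdot\frac{\Gamma(u+y)}{\Gamma(0)}\in[F_y]\cdot[F_{u+y}].$$
So $g$ has order $0$ at every $c\neq0$. On the other hand, $v(z-u-a)=v(u)$ for all $a\in k$, and $v(z-a)=0$ for all but at most one $a$. So $g$ has order $\sigma_{\mu_0}(u)=-\epsilon$ at $c=0$. This is impossible, because the orders of a rational function on $\PP^1$ sum to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:super}]
Lemmas \ref{l:ring} and \ref{l:valring} give everything except uniqueness. Let $(\tilde\psi,\tilde\epsilon)$ be a second solution. Since $k^\times$ is divisible, $\tilde\psi$ restricts to an embedding $\tilde\theta:k\to\kappa$.

If $\tilde\psi(z)\in\kappa\cup\{\infty\}$, then $A_z$ is finite. If $\tilde\psi(z)\in L\setminus\kappa$, then $z$ is large and $(\tilde\theta,\tilde\psi z)$ describes $\pi_z$. The elements of the second kind generate the valuation ring of $\tilde\psi$ additively, so that ring is $\OO$.

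Let $z$ be large. For nearly all $a\in k$, the fiber of $\psi z$ over $\theta(a)$ equals the fiber of $\tilde\psi z$ over $\tilde\theta(a)$. So the image of $C_z$ in $\PP^1\times\PP^1$ is purely inseparable over both factors. Thus $\tilde\psi z=g((\psi z)^q)$ with $g\in\PGL_2(\kappa)$ and $q\in p^{\Z}$, and $\tilde\theta(a)=g(\theta(a)^q)$ for nearly all $a$. It follows that $g$ is additive and multiplicative on a Zariski dense set of pairs, so $g$ is the identity. Hence $\tilde\theta=\theta^q$, which shows that $q$ does not depend on $z$. Therefore $\tilde\psi=\psi^q$.
\end{proof}

\section{Results for Galois groups}

Fix compatible systems of $\ell$-power roots of unity in $k$ and $\kappa$, and use them to identify $M^\times/n$ with $H^1(G_M,\Z/n)$. Two classes have cup product zero if and only if the corresponding map $G_M\to(\Z/n)^2$ lifts to the Heisenberg group over $\Z/n$. Such a lift factors through $\Pi^c_M$. So for each type of Galois group considered below, a homomorphism from the group of $L$ to the group of $K$ induces maps $K^\times/n\to L^\times/n$ that send $z$ and $1-z$ to commuting classes.

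\subsection{Absolute and pro-$\ell$ Galois groups}

In this subsection $\widetilde M$ denotes either the separable closure or the maximal pro-$\ell$ extension of $M$, the same choice being made throughout. Put $\G_M=\Gal(\widetilde M/M)$.

\begin{thm}\label{t:galois}
Let $K_0$ be a function field over $k$, and let $K$ be any field containing $K_0$. Let $\Phi:\G_L\to\G_K$ be a homomorphism whose composite with $\G_K\to\G_{K_0}$ is open. If this composite does not factor through $\G_L\to\G_F$ for any pencil $F$, then there is a place $\psi:\widetilde K\to\widetilde L\cup\{\infty\}$, trivial on $K_0$, such that
$$\psi(\Phi(s)z)=s\,\psi(z)\qquad\text{for all }s\in\G_L,\ z\in\widetilde K.$$
It is unique up to a power of Frobenius, and it maps $K$ into $L\cup\{\infty\}$.
\end{thm}

For $K=K_0$ the place is an embedding, and we obtain statement {\bf A}.

\begin{proof}
For a finite Galois subextension $K'$ of $\widetilde K/K$, let $L'$ be the fixed field of $\Phi^{-1}(\G_{K'})$. Let $\phi':K'^\times/\ell\to L'^\times/\ell$ be the induced compatible map, and write $\phi$ for this map when $K'=K$. The composite $K_0^\times/\ell\to L'^\times/\ell$ has finite kernel, so \ref{p:B} applies to each $\phi'$.

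Suppose first that $\phi(K_0^\times)\subset[F]$ for a pencil $F$. We show that the composite factors through $\G_F$; for this we may assume that $K=K_0$. Let $N$ be the kernel of the surjection $\G_L\to\G_F$, and let $V=\G_{K'}$ be an open normal subgroup of $\G_K$ contained in the image of $\Phi$. Then $\phi'$ is injective.

If the image of $\phi'$ did not lie in a pencil, \ref{p:B} would give an embedding $K'\to L'$ whose image contains two elements algebraically independent over $\kappa$. The same would be true of the image of $K$. Then $\phi'(K^\times)$ would have infinite intersection with the groups of two different pencils, contrary to our supposition. So the image of $\phi'$ lies in a pencil of $L'$, necessarily the one containing $F$.

The classes of that pencil vanish on $N\cap\G_{L'}$. Hence every homomorphism $V\to\Z/\ell$ vanishes on $\Phi(N)\cap V$, and this group contains the commutators $[\Phi(N),V]$. So $\Phi(N)$ acts trivially on $H^1(V,\Z/\ell)=K'^\times/\ell$. But $\Gal(K'/K)$ acts faithfully on $K'^\times/\ell$: a nontrivial element moves some prime divisor, and there is a function of order $1$ along that divisor and order $0$ along its image. Thus $\Phi(N)\subset V$ for all such $V$, and $\Phi(N)=1$.

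Under the hypothesis of the theorem, therefore, we are in Situation \ref{sit} for $\phi$, and hence for every $\phi'$. Theorem \ref{t:super} gives places $\psi':K'\to L'\cup\{\infty\}$. If $K'\subset K''$, then $\psi'$ and $\psi''|_{K'}$ are both solutions for the map $K'^\times/\ell\to L''^\times/\ell$, so they differ by a power of Frobenius. We normalize all these places to have the same restriction to $k$. They then glue to a place $\psi$ of $\widetilde K$.

For $s\in\G_L$, the place $s^{-1}\psi'\Phi(s)$ is again a solution for $\phi'$, with the same restriction to $k$. So it equals $\psi'$, which proves equivariance. Conversely, by Kummer theory any equivariant place trivial on $k$ restricts to a solution for each $\phi'$. This gives uniqueness. The last assertion follows from equivariance.
\end{proof}

\begin{proof}[Proof of the Corollary]
Put $K=\C(X)$ and $L=\C(Y)$, and let $\Phi$ be open and nonzero on $H^d$. It does not factor through $G_F$ for a pencil $F$, since $G_F$ has cohomological dimension $1$. So it is induced by an embedding $\psi:K\to L$, whose restriction to $\C$ we call $\theta$. Then $\Phi$ factors through the Galois group of the compositum $\psi(K)\C$. The cohomological dimension of this field is its transcendence degree over $\C$, which must therefore be $d$. This says that $Y\dashrightarrow X\otimes_\theta\C$ is dominant.

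Conversely, a dominant map induces an open homomorphism. It is smooth at some point lying over a smooth closed point $Q$ of $X$. The cup product of a system of local parameters at $Q$ pulls back to a class with nonzero iterated residue. The last assertion follows because unirationality is unaffected by extension of an algebraically closed ground field.
\end{proof}

\subsection{Abelian-by-central Galois groups}

By Kummer duality, statement {\bf C} is a consequence of the following.

\begin{thm}\label{t:central}
Let $K$ be a function field over $k$. Let $\phi_n:K^\times/n\to L^\times/n$ be homomorphisms, compatible with reduction in $n$, such that $\phi_n(z)$ and $\phi_n(1-z)$ always commute. Assume that $\phi_\ell$ has countable kernel. Then either there is a pencil $F$ such that every $\phi_n$ takes values in $F^\times/n$, or there is an embedding $\psi:K\to L$ and an $\epsilon\in\Z_\ell^\times$ with $\phi_n=\psi^\epsilon$ for all $n$.
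\end{thm}
\begin{proof}
Every $x\in K\setminus k$ is large for $\phi_\ell$. By \eqref{e:steinberg} the elements of $\phi_n(k(x)^\times)$ commute pairwise, so Lemma \ref{l:central} gives $\phi_n(x)\in F_x^\times/n$. If all the $F_x$ coincide, we are done. Otherwise \ref{p:B} gives an embedding $\psi$ such that $\phi_\ell$ is a nonzero power of $\psi$ and $F_x=F(\psi x)$ for all such $x$.

Suppose that $\phi_n=\psi^e$ with $e\in\Z$. The $n$th power map identifies $L^\times/\ell$ with $L^{\times n}/L^{\times n\ell}$. So $\phi_{n\ell}/\psi^e=\beta^n$ for a homomorphism $\beta:K^\times\to L^\times/\ell$. We have $\beta(x)^n\in F_x^\times L^{\times n\ell}$, and $F_x$ is algebraically closed in $L$, so $\beta(x)\in[F_x]$. By Lemma \ref{l:scalar}, $\beta=\psi^{e'}$ for some integer $e'$, and hence $\phi_{n\ell}=\psi^{e+ne'}$. These exponents converge to the required $\epsilon$.
\end{proof}

\subsection{Counterexamples over countable fields}\label{ss:counter}

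\begin{prop}\label{p:counter}
Let $K$ be a function field over a countable algebraically closed field $k$, and assume that $K$ and $L$ both have transcendence degree at least $2$. There is an injective compatible homomorphism $\phi:K^\times/\ell\to L^\times/\ell$ whose image lies in no pencil and which is not a multiple of a map induced by a field embedding.
\end{prop}
\begin{proof}
Choose $f,g\in L^\times$ with $f\cup g\neq0$, for instance two local parameters at a point of a model. We construct $a_1,a_2,\dots\in L^\times$ inductively. Let $L_i$ be obtained from $L$ by adjoining $\ell$th roots of $f,g,a_1,\dots,a_{i-1}$. Choose a prime divisor $\mu$ along which these elements are units and which splits completely in $L_i$. (Take the image of a component of a general level set of a nonconstant primitive element of $L_i/L$.) By approximation, there is a norm $a_i$ from $L_i$ whose order along $\mu$ is prime to $\ell$. Then $a_i$ is independent of the earlier classes, and it commutes with each of them because it is a norm from the corresponding cyclic extension.

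Since $K$ is countable, there is an isomorphism $\iota$ from $K^\times/\ell$ onto the span of the $a_i$. Choose a valuation of $K$ with value group $\Z^2$, and let $\sigma,\tau$ be its two coordinates modulo $\ell$. Put
$$\phi(z)=f^{\sigma(z)}g^{\tau(z)}\iota(z).$$
This map is injective, and
$$\phi(z)\cup\phi(w)=\bigl(\sigma(z)\tau(w)-\sigma(w)\tau(z)\bigr)\,f\cup g.$$
As $\sigma$ and $\tau$ alternate, $\phi$ is compatible. The cup products on its image span a space of dimension exactly $1$.

On a pencil all cup products vanish, so the image lies in no pencil. If $\phi$ were a multiple of an embedding $\psi$, there would therefore be $x,y\in K$ with $\psi x$ and $\psi y$ algebraically independent over $\kappa$. The classes $\psi(x-a)\cup\psi(y)$ with $a\in k$ have nonzero residues along infinitely many divisors in total, so they span a space of infinite dimension. This is a contradiction.
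\end{proof}

The construction gives no homomorphism of absolute or pro-$\ell$ Galois groups, so it leaves the following open.

\begin{question}
Do statements {\bf A} and {\bf C} of the Main Theorem hold for $k=\overline{\mathbf Q}$ or $k=\overline{\F}_p$?
\end{question}

\end{document}
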